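\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\FM}{\mathrm{FM}}

\newtheorem{Lemma}{Lemma}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Proposition}{Proposition}

\begin{document}

\centerline{\Large\bf Tannaka groups of abelian varieties over finite fields}
\smallskip
\centerline{\Large\bf are almost simply connected}

\bigskip\bigskip
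\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small {\bf Abstract}: Convolution of $l$-adic perverse sheaves on an abelian variety over $\overline{\mathbb F}_p$ defines a pro-reductive group that maps onto the fundamental group of the dual abelian variety. Weissauer proved that the kernel is connected. We prove that it is a product of simply connected almost simple groups. Hence, after an explicit isogeny, all representations of a covering group of a connected Tannaka group come from perverse sheaves. The degree of the covering may be divisible by $p$.}

\section{Introduction}

Let $k$ be the algebraic closure of a finite field of characteristic $p$, let $\Lambda=\overline\Q_l$ with $l\neq p$, and let $X$ be an abelian variety of dimension $g$ over $k$.

Suppose for a moment that $X$ is the Jacobian of a non-hyperelliptic curve. After suitable translations, the convolution powers of the intersection complex of the curve are governed by the group $Sl(2g-2)$, and the Brill-Noether varieties $W_i$ give fundamental representations of this group; see [W, section 1]. The theta divisor alone only sees the quotient $Sl(2g-2)/\mu_{g-1}$. So the curve realizes the universal covering of the group attached to the theta divisor. We show that such a realization exists for every perverse sheaf on every abelian variety over $k$, up to an isogeny.

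\medskip
We recall the setting of [KrW], [W2] and [W]. Let $P(X)$ be the category of semisimple perverse $\Lambda$-sheaves on $X$ that are defined over a finite subfield of $k$. Dividing out the objects of Euler characteristic $\chi=0$, called negligible, one obtains a semisimple Tannakian category $\overline P(X)$ under the convolution product $*$. Its group
$$\bG=\bG_{geom}(X)$$
is pro-reductive; the super group $\bG(X)$ of [W] is $\bG\times\mathbb G_m$. An object $K$ defines an algebraic quotient $\bG(K)$ of $\bG$ with a faithful representation $V(K)$ of dimension $\chi(K)$. The skyscraper sheaves $\delta_x$ define a surjection
$$\pi_X:\ \bG\ \longrightarrow\ \Gamma:=Hom(X(k),\Lambda^*)\ ,$$
whose target is written $\pi_1^{et}(\hat X,0)(-1)$ in [W]. The main theorem of that paper [W, theorem 2] says that the kernel of $\pi_X$ is the connected component $\bG^0$. We strengthen it as follows.

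\begin{Theorem}\label{main}
The kernel of $\pi_X$ is a direct product of simply connected almost simple algebraic groups over $\Lambda$.
\end{Theorem}

For an integer $b\geq1$ the direct image under the multiplication $[b]:X\to X$ is a tensor functor. It induces an endomorphism $\bG([b])$ of $\bG$. For a homomorphism $\rho:\bG\to G$ we put $\rho_b=\rho\circ\bG([b])$.

\begin{Theorem}\label{lifting}
Let $\rho:\bG\to G$ be a homomorphism to an affine algebraic group, and let $\tilde G\to G$ be a surjection whose kernel is finite, central and annihilated by $b^2$. Then $\rho_b$ lifts to $\tilde G$. In particular, if $G=\bG(K)$ and $\tilde G$ is connected, then $\tilde G\cong\bG(L)$ for some $L\in P(X)$, in such a way that $[b]_*K$ corresponds to the inflation of $V(K)$.
\end{Theorem}

In this generality the condition on $b$ cannot be weakened for kernels of order prime to $p$ (section \ref{isog}). The following two consequences describe the perverse sheaves that one obtains.

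\begin{Corollary}\label{c1}
For every $K\in\overline P(X)$ there exist $b\geq 1$ and simple perverse sheaves $L_1,\dots,L_s$ such that the Tannakian category generated by the $L_i$ contains $[b]_*K$ and has the polynomial ring $\Z[L_1,\dots,L_s]$ as its Grothendieck ring. Each simple object of this category is a convolution product of simple objects with almost simple Tannaka groups.
\end{Corollary}

\begin{Corollary}\label{c2}
If $V(K)$ is the standard representation of $\bG(K)=SO(2s+1)$, there exists a simple perverse sheaf $S$ with $\chi(S)=2^s$ and $S*S\cong\bigoplus_{i=0}^s\bigwedge^i([2]_*K)$ in $\overline P(X)$.
\end{Corollary}

{\it Earlier work}. Over $\mathbb C$, Kr\"amer [Kr1] extended Weissauer's theorem to holonomic $\cD$-modules, and Podelski [P] extended it further to semi-abelian varieties. These results concern the group of components. For coverings, Kr\"amer [Kr2] showed over $\mathbb C$ that the representations of a covering group are realized by Lagrangian cycles after an isogeny. He pointed out the problem of realizing them by $\cD$-modules, in particular for spin groups. Theorem \ref{lifting} solves this problem for perverse sheaves over $k$. Our method depends on Frobenius, and the case $k=\mathbb C$ of [W] is not considered here.

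\medskip
{\it The method}. After an isogeny, $X$ lifts together with its Frobenius endomorphism to an abelian scheme $A$ over a $p$-adic ring. Frobenius then acts on the rigid analytic space $Y$ of line bundles with flat connection on the generic fiber of $A$. We show that the simple objects of $\overline P(X)$ correspond to the simple Frobenius periodic reflexive sheaves on $Y$, up to twists (theorem \ref{compare}). On $Y$ the obstruction to lifting a projective representation is a class in $H^2(\hat A,\mu_d)$, and an isogeny kills it.

The idea to view a Tannaka group as the structure group of a bundle on this moduli space, away from codimension two, is taken from [Kr1]. Comparing the groups of companions through their Grothendieck semirings follows Chin [Ch] and D'Addezio [DA]. The deepest inputs are Caro's theorem on holonomic arithmetic $\cD$-modules and the existence of companions, one direction of which we quote from Kedlaya's preprint [K2]. Both are stated in section \ref{Groth}.

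\medskip
Section \ref{isog} reduces all the above statements to proposition \ref{key}. In sections \ref{per} and \ref{Brauer} we study periodic sheaves on $Y$ and solve the lifting problem for them. Sections \ref{Fourier}, \ref{level} and \ref{vanish} identify these sheaves with holonomic arithmetic $\cD$-modules. Section \ref{Groth} returns to $l$-adic sheaves and completes the proof.

\section{Isogenies}\label{isog}

For an isogeny $f:X\to X'$ the tensor functor $f_*$ identifies $\bG_{geom}(X')$ with an open subgroup of $\bG_{geom}(X)$ [W, section 2]. So $\bG^0$ depends only on the isogeny class of $X$, and $\bG([b])$ restricts to an automorphism of $\bG^0$. On $\Gamma$ it induces multiplication by $b$, since $[b]_*\delta_x=\delta_{bx}$.

Let $E$ denote a finite extension of $\Q_p$, with ring of integers $\mathfrak o$, uniformizer $\varpi$ and residue field $\kappa=\mathbb F_q$. We call $X$ {\it liftable} if for some $E$ there exists an abelian scheme $A$ over $\mathfrak o$, whose special fiber $X_0$ is a model of $X$, with an endomorphism $F$ that lifts the $q$-Frobenius of $X_0$. By the lifting theorem of Honda and Tate [T, th.~2], every abelian variety over $k$ is isogenous to the reduction of a product of abelian varieties with complex multiplication. Frobenius is one of the complex multiplications, so every $X$ is isogenous to a liftable one.

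\begin{Proposition}\label{key}
Let $X$ be liftable and let $\rho:\bG\to G$ be a surjection onto a connected algebraic group. Then for some $b\geq1$ the map $\rho_b$ factors over a surjection of $\bG$ onto a connected, simply connected semisimple group.
\end{Proposition}

{\it Proof of theorem \ref{main}, assuming proposition \ref{key}}. We may suppose that $X$ is liftable. Let $\rho:\bG\to G$ be any algebraic quotient. By [W, theorem 2] the group $G/G^0$ is a quotient of $\Gamma$. If $c$ is its order, $\rho_c$ therefore has image $G^0$. Apply the proposition to $\rho_c$. Since $\bG([bc])$ is an automorphism on $\bG^0$, the map $\rho:\bG^0\to G^0$ factors over a simply connected semisimple quotient of $\bG^0$. So these quotients are cofinal. A surjection between simply connected semisimple groups is the projection onto a set of almost simple factors, and the theorem follows. \qed

\medskip
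{\it Proof of theorem \ref{lifting}}. Let $\mu$ be the kernel of $\tilde G\to G$, and pull this extension back to $\bG$. By theorem \ref{main} it splits over $\bG^0$. The image of the splitting is the connected component of the extension, hence is normal. So the extension comes from a central extension of $\Gamma$ by $\mu$. Pullback under $b:\Gamma\to\Gamma$ multiplies the commutator pairing $\Gamma\times\Gamma\to\mu$ by $b^2$, and thus gives a commutative extension. It splits, because the character group $X(k)$ of $\Gamma$ is divisible. Hence $\rho_b$ lifts. If $\rho$ is surjective and $\tilde G$ is connected, the lift is surjective, since the image of $\bG([b])$ contains $\bG^0$. \qed

\medskip
For $g>0$ and $n$ prime to $p$, consider a surjection $\rho:\bG\to\Gamma\to(\Z/n)^2$ and the Heisenberg extension of $(\Z/n)^2$ by $\mu_n$. The same commutator computation shows that $\rho_b$ lifts only if $n$ divides $b^2$.

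For corollary \ref{c1}, first replace $K$ by some $[c]_*K$ with connected group, apply theorem \ref{lifting} to the universal covering, and let the $L_i$ be its fundamental representations. For corollary \ref{c2}, take $b=2$ and the spin representation.

\medskip
From now on we fix $A$ and $F$ as above.

\section{Periodic sheaves}\label{per}

Let $\hat A$ be the dual abelian scheme and $r:A^\natural\to\hat A$ its universal vector extension. It parametrizes the rigidified line bundles in $Pic^0(A)$ together with an integrable connection, and it is a torsor over $\hat A$ under the vector group $V=H^0(A,\Omega^1_{A/\mathfrak o})$ [MM]. Pullback of connections under $F$ defines an endomorphism $\phi$ of $A^\natural$. It lies over the dual isogeny $\hat F$, and it is finite etale on the generic fiber. Its restriction to $V$ is divisible by $\varpi$, since Frobenius has differential zero.

Let $Y$ be the rigid analytic space attached to $A^\natural_E$. Cover the formal completion of $\hat A$ by affine open subsets, and trivialize the torsor $r$ over each of them. Over the generic fiber $S$ of such a subset we get $r^{-1}(S)=S\times\mathbb A^{g,an}$. For $t\geq1$ in $|E^*|$ let $\mathbb B_t$ be the closed polydisc of radius $t$. The sets $S\times\mathbb B_t$ glue to a smooth connected open subspace $B_t\subset Y$, and $B=B_1$ is the generic fiber of the formal completion of $A^\natural$. In these coordinates $\phi$ is affine linear, with integral constant term and with linear part divisible by $\varpi$. Hence
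\begin{equation}\label{contract}
\phi(B_t)\subseteq B_{\max(1,|\varpi|t)}\ .
\end{equation}

{\it Conventions}. We pass to the direct limit over all finite extensions of $E$, so that our categories are linear over $\overline E=\overline\Q_p$. When dealing with finitely many objects, we enlarge $E$ and replace $F$ by a power, so that they are defined over $E$.

For a category $\mathbf C$ with an endofunctor $T$, a {\it periodic object} is an object $x$ together with an isomorphism $u:T^nx\to x$ for some $n\geq1$. Morphisms of periodic objects are the morphisms in $\mathbf C$ that commute with iterates of the structure maps for some common period. Let $\mathbf C[T^{-1}]$ be the direct limit of $\mathbf C\to\mathbf C\to\cdots$ along $T$. The categories $\mathbf C$ and $\mathbf C[T^{-1}]$ have equivalent categories of periodic objects. Indeed, objects, morphisms and identities between morphisms occur at a finite stage of the limit, and $u$ identifies $(T^nx,T^nu)$ with $(x,u)$.

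Let $\cE$ be the abelian category of periodic coherent sheaves on $Y$ for $T=\phi^*$. It is equivalent to the category of periodic coherent sheaves on $B$. For if $(\cV,u)$ is given on $B$, the sheaves $\phi^{nj*}\cV$ on $\phi^{-nj}(B)$ are glued by $u$, and these open sets exhaust $Y$ by (\ref{contract}).

\begin{Lemma}\label{pic}
The map $r^*:Pic(\hat A_E)\to Pic(Y)$ is bijective, and $\cO(Y)^*=E^*$.
\end{Lemma}

{\it Proof}. Let $R$ be the ring of a smooth affine formal $\mathfrak o$-scheme with connected special fiber. Since $R$ is regular and complete and $\varpi$ is a prime element, we have $Pic(R[1/\varpi])=Pic(R)=Pic(R/\varpi)$ and $R[1/\varpi]^*=E^*R^*$. Apply this to $S$ and to $S\times\mathbb B_t$, whose reductions differ by a factor $\mathbb A^g$. It follows that all line bundles on $S\times\mathbb B_t$ come from $S$. It also follows that a unit on $S\times\mathbb B_t$ with value $1$ along $S\times0$ has the form $1+h$ with $|h|<1$. Then $|h|\leq t'/t$ holds on $S\times\mathbb B_{t'}$ for $t'\leq t$.

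Letting $t\to\infty$ we get $r_*\cO_Y^*=\cO^*$. Now take a line bundle on $r^{-1}(S)$ with a trivialization along $S\times0$, and extend this to a trivialization on $S\times\mathbb B_t$ for each $t$. By the same estimate these converge to a trivialization on $r^{-1}(S)$. So every line bundle on $Y$ is trivial locally over $\hat A_E^{an}$, and the lemma follows from GAGA. \qed

\begin{Lemma}\label{div}
Let $n\geq1$.
\begin{enumerate}
\item A line bundle $\mathcal L$ on $Y$ with $\phi^{n*}\mathcal L\cong\mathcal L$ is the pullback of a torsion point of $Pic^0(\hat A_E)$.
\item A function $f\in\cO(Y)$ with $\phi^{n*}f=cf$ for some $c\in E^*$ is constant.
\item A closed analytic subset $Z\neq Y$ with $\phi^{-n}(Z)=Z$ has codimension at least two.
\end{enumerate}
\end{Lemma}

{\it Proof}. By lemma \ref{pic} we have $\mathcal L=r^*L$ with $\hat F^{n*}L\cong L$. The eigenvalues of $\hat F$ on $H^2(\hat A_{\overline E},\Q_l)$ have absolute value $q$. So $L$ lies in $Pic^0(\hat A_E)=A_E$, and there it lies in the kernel of the isogeny $F^n-1$. This proves 1.

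For $t>1$, (\ref{contract}) gives $|c|\cdot\|f\|_{B_t}\leq\|f\|_{B_{|\varpi|t}}$. So $\|f\|_{B_t}$ grows at most polynomially in $t$, and $f$ is a polynomial of bounded degree along the fibers of $r$. Such functions are the sections of an algebraic vector bundle on $\hat A_E$. Hence $f$ is algebraic by GAGA. Since $H^0(A_E^\natural,\cO)=E$ [L, th.~2.4.1], assertion 2 follows.

Let $D$ be the reduced divisor formed by the components of $Z$ of codimension one. Then $\phi^{n*}D=D$, because $\phi$ is finite etale. By 1 a positive multiple of $D$ is the divisor of some $f\in\cO(Y)$. The unit $\phi^{n*}f/f$ is constant by lemma \ref{pic}. So $f$ is constant by 2, and $D=0$. \qed

\medskip
Let $\overline\cE$ be the quotient of $\cE$ by the Serre subcategory of objects of generic rank zero. By lemma \ref{div}.3 these objects have support of codimension at least two. Hence the double dual identifies $\overline\cE$ with the full subcategory of reflexive objects of $\cE$. The category $\overline\cE$ is a rigid abelian tensor category, with $End(\mathbf 1)=\overline E$ by lemma \ref{div}.2. Let $\Omega$ be the fraction field of $\hat\cO_{Y,0}\otimes_E\overline E$. Tensoring the stalk at the origin with $\Omega$ is a fiber functor. So $\overline\cE$ is Tannakian, and it is neutral since $\overline E$ is algebraically closed (Deligne, see [Co, 6.4]). Let $\Pi$ be its Tannaka group, and let $\Pi^{red}$ be the quotient defined by the semisimple objects.

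The periodic structures on $\cO_Y$ form a group $\Theta\cong\overline E^*\otimes\Q$ of characters of $\Pi^{red}$; the structure $u=c$ of period $n$ corresponds to $c\otimes\frac1n$. Tensoring with an element of $\Theta$ is called a {\it twist}. Let $\Theta^\vee$ be the pro-torus with character group $\Theta$, and put
$$\bH=Kern(\Pi^{red}\to\Theta^\vee)\ .$$

\begin{Lemma}\label{H}
We have $\Pi^{red}\cong\bH\times\Theta^\vee$. So the representation ring of $\bH$ is the Grothendieck ring of $\overline\cE$ modulo twists. All characters of $\bH$ have finite order.
\end{Lemma}

{\it Proof}. Surjections of reductive groups, connected or not, are surjective on connected centers. Let $C\subseteq\Pi^{red}$ be the limit of the connected centers of the algebraic quotients. A character of $\Pi^{red}$ that is trivial on $C$ has finite order. Since $\Theta$ is torsion free, it therefore embeds into the character group of $C$. Since $\Theta$ is divisible, this embedding has a retraction. The retraction defines a central section $\Theta^\vee\to\Pi^{red}$. Finally, every object of rank one has a power in $\Theta$ by lemma \ref{div}.1. \qed

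\section{Projective representations}\label{Brauer}

In the next lemma $d$ may be divisible by $p$; only the characteristic of $E$ matters.

\begin{Lemma}\label{purity}
Let $Z\subset Y$ be a closed analytic subset of codimension at least two, and let $Sp(R)\subset Y$ be an affinoid open subset. For $d\geq1$ and $i\leq2$ the following maps of etale cohomology groups are bijective:
$$H^i(\hat A_E,\mu_d)\to H^i(Y\setminus Z,\mu_d)\ ,\qquad H^i(Spec(R)\setminus Z,\mu_d)\to H^i(Sp(R)\setminus Z,\mu_d)\ .$$
\end{Lemma}

{\it Proof}. We use two comparison theorems [H, cor.~3.2.3 and th.~3.8.1]; see also [Ha]. First, $Spec(R)$ and $Sp(R)$ have the same cohomology with coefficients in $\mu_d$. Second, for morphisms between schemes of finite type over an affinoid algebra of characteristic zero, higher direct images of constructible sheaves commute with analytification.

Let $j$ be the inclusion of the complement of $Z$. On the regular excellent $\Q$-scheme $Spec(R)$, cohomological purity gives $j_*\mu_d=\mu_d$ and $R^1j_*\mu_d=R^2j_*\mu_d=0$. So the same holds on $Sp(R)$ and on $Y$, and we may assume $Z=\emptyset$. The assertion for $R$ is then the first comparison theorem. By the second one, $H^i(Y,\mu_d)=H^i(A^\natural_E,\mu_d)$. This equals $H^i(\hat A_E,\mu_d)$, since $r$ is an affine space bundle in characteristic zero. \qed

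\medskip
Multiplication by $b$ on $Y$ commutes with $\phi$ and defines an exact tensor endofunctor $[b]^*$ of $\overline\cE$. For a homomorphism $\sigma:\Pi\to G$, let $\sigma_b$ be the homomorphism obtained by composing $Rep(G)\to\overline\cE$ with $[b]^*$. It is well defined up to conjugation.

\begin{Proposition}\label{proj}
For every $\sigma:\Pi\to PGl(d)$ the homomorphism $\sigma_d$ lifts to $Sl(d)$.
\end{Proposition}

{\it Proof}. The conjugation action on $d\times d$ matrices defines an algebra $\cA$ in $\overline\cE$, which we view as a reflexive sheaf of period $n$. Let $U$ be the locus where $\cA$ is locally free. It satisfies $\phi^{-n}(U)=U$, and its complement has codimension at least two. The map $\cA\otimes\cA^{op}\to\mathcal End(\cA)$ is an isomorphism in $\overline\cE$, hence on $U$. So $\cA|_U$ is an Azumaya algebra. It defines a $PGl(d)$-torsor, and thus a class in $H^2(U,\mu_d)=H^2(\hat A_E,\mu_d)$.

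{\it The obstruction}. On $H^2(\hat A_{\overline E},\mu_d)$ the map $[d]^*$ is multiplication by $d^2$, hence zero. After enlarging $E$, the class of $\cA'=[d]^*\cA$ on $U'=[d]^{-1}(U)=Y\setminus Z$ therefore vanishes. So its torsor lifts to $Sl(d)$. Such a lift is a vector bundle $\cW$ on $U'$ with an isomorphism $\det\cW\cong\cO$ and an isomorphism of algebras $\mathcal End(\cW)\cong\cA'|_{U'}$.

{\it Periodicity}. The isomorphism classes of lifts form a principal homogeneous space under $H^1(U',\mu_d)=H^1(\hat A_E,\mu_d)$, which is a finite group. Pullback under $\phi^n$, combined with the periodic structure of $\cA'$, maps this finite set to itself. Choose a periodic point $\cW$ of this map. Then $\cW$ has a periodic structure that is compatible with both isomorphisms.

{\it Extension to $Y$}. Let $Sp(R)\subset Y$ be affinoid. Since $\cA'$ is coherent on $Y$, it comes from an Azumaya algebra on the scheme $Spec(R)\setminus Z$. By lemma \ref{purity} for $i=2$ the torsor of this algebra lifts to $Sl(d)$. By the same lemma for $i=1$ every analytic lift comes from an algebraic one. So $\cW$ is, on $Sp(R)\setminus Z$, the restriction of a finitely generated reflexive $R$-module $W$. For $j:U'\hookrightarrow Y$ we have $j_*\cO=\cO$ by the second Riemann extension theorem [Lu]. Writing $W$ as the kernel of a map between free modules of finite rank, we see that $j_*\cW$ is the coherent sheaf attached to $W$ on $Sp(R)$.

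Hence $j_*\cW$ is an object of $\overline\cE$ of rank $d$, with trivial determinant and with endomorphism algebra $\cA'$. It defines the required lift. \qed

\begin{Corollary}\label{cover}
Let $G$ be a connected semisimple group with universal covering $\tilde G$, and let $\sigma:\Pi\to G$ be a homomorphism. Then $\sigma_b$ lifts to $\tilde G$ for some $b\geq 1$.
\end{Corollary}

{\it Proof}. Choose irreducible representations $W_i$ of $\tilde G$ whose sum is faithful. Let $G_1$ be the fiber product of $G$ and $\prod Sl(W_i)$ over $\prod PGl(W_i)$. Then $\tilde G$ is a normal subgroup of $G_1$ with finite abelian quotient. By proposition \ref{proj} some $\sigma_c$ lifts to $G_1$. The characters of $G_1/\tilde G$ then define finitely many objects of $\overline\cE$ of rank one and finite order. By lemma \ref{div}.1 some $[c']^*$ sends them into the torsion free group $\Theta$, and so makes them trivial. Hence $\sigma_{cc'}$ lifts to $\tilde G$. \qed

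\section{Fourier transform}\label{Fourier}

Let $\hat\cD^{(m)}$ be Berthelot's sheaf of $p$-adically completed differential operators of level $m$ on the formal completion of $A$, and let $\cD^\dagger_\Q=\varinjlim\hat\cD^{(m)}_\Q$ [B1]. We work with right modules and put
$$\bD_m=D^b_{coh}(\hat\cD^{(m)}_\Q)\ ,\qquad\bD_\dagger=D^b_{coh}(\cD^\dagger_\Q)\ .$$
These categories have direct images $f_+$, a duality $\mathbb D$, and the convolution $M*N=a_+(M\boxtimes N)$ for the group law $a$. Fix a basis $\partial_1,\dots,\partial_g$ of the invariant vector fields on $A$. The uncompleted ring $\cD^{(0)}$ is free over $\cO$ on the monomials $\partial^\alpha$. We write $\overline\cD$ for its reduction modulo $\varpi$.

Let $\cP$ be the Poincar\'e bundle on $A\times\hat A$, and let $\cF\mapsto\hat\cF$ be the transform with kernel $\cP$. Over a field it is an equivalence [M]. The pullback $\cP^\natural$ of $\cP$ to $A\times A^\natural$ carries the universal connection along $A$. On the formal completions, with completed tensor products, we define
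$$\FM(N)=Rp_{2*}\bigl(p_1^{-1}N\ \hat\otimes^L_{\hat\cD^{(0)}}\ \cP^\natural\bigr)\ .$$
This commutes with derived reduction modulo $\varpi$, and $\FM(\cF\otimes_\cO\hat\cD^{(0)})=r^*\hat\cF$. In characteristic zero this is the transform of Laumon [L] and Rothstein [R]; see also [PR]. Its formal version was introduced by Viguier [Vg]. We prove the properties that we need.

\begin{Lemma}\label{kernel}
For complexes $N$ of quasi-coherent $\overline\cD$-modules, the natural map $\hat N\to r_*\FM(N)$ is an isomorphism.
\end{Lemma}

{\it Proof}. It suffices to show that the inclusion of $\cP$ extends to an isomorphism of left modules $\overline\cD\otimes_\cO\cP\to(1\times r)_*\cP^\natural$. For a local generator $s$ of $\cP$ write $\partial_is=t_is$. Translation by $v\in V$ changes the function $t_i$ by the constant $v(\partial_i)$. So $t_1,\dots,t_g$ are coordinates on the torsor $1\times r$, and the derivatives $\partial_j(t_i)$ are constant along its fibers. Hence $\partial^\alpha s=(t^\alpha+\hbox{terms of lower degree})\,s$, which proves the claim. \qed

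\begin{Proposition}\label{FM}
The functor $\FM$ induces equivalences $D^b_{coh}(\overline\cD)\cong D^b_{coh}(X_0^\natural)$ and $\bD_0\cong D^b_{coh}(B)$. For $M,N\in\bD_0$ the following holds:
\begin{enumerate}
\item There are functorial isomorphisms $\FM(F_+N)\cong\phi^*\FM(N)$, $\FM([b]_+N)\cong[b]^*\FM(N)$ and $\FM(M*N)\cong\FM(M)\otimes^L\FM(N)$.
\item The alternating sum of the ranks of the $\cH^i\FM(N)$ is the Euler characteristic of the de Rham cohomology of $N$.
\item The sheaves $\cH^i\FM(\mathbb DN)$ and $\cH^{-i}\FM(N)$ have the same rank.
\end{enumerate}
\end{Proposition}

{\it Proof}. Modulo $\varpi$, both $\cD^{(0)}$ and $r_*\cO$ are filtered rings whose associated graded ring is a polynomial ring over the structure sheaf of an abelian variety. So Serre's theorems on ample twists hold for their coherent modules. By lifting sections, every coherent module over the completed rings is a quotient of $\cF\otimes\hat\cD^{(0)}$, respectively of $r^*\cF$, for a vector bundle $\cF$. Both rings have finite homological dimension [B2, 4.4]. Hence the objects $\cF\otimes\hat\cD^{(0)}$ and their transforms $r^*\hat\cF$, for perfect complexes $\cF$, generate the two coherent derived categories under cones and direct summands.

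It remains to see that
$$RHom(\cF\otimes\hat\cD^{(0)},N)\ \longrightarrow\ RHom(r^*\hat\cF,\FM(N))$$
is an isomorphism. Both sides are derived $\varpi$-complete, so we may reduce modulo $\varpi$. By lemma \ref{kernel} the map then becomes $RHom_\cO(\cF,N)\to RHom_\cO(\hat\cF,\hat N)$, which is an isomorphism by Mukai's theorem. Inverting $p$ gives the equivalence for $\bD_0$.

Assertion 1 follows from the projection formula and the K\"unneth formula, using the isomorphisms of connections $(F\times1)^*\cP^\natural\cong(1\times\phi)^*\cP^\natural$, $([b]\times1)^*\cP^\natural\cong(1\times[b])^*\cP^\natural$ and $(a\times1)^*\cP^\natural\cong p_{13}^*\cP^\natural\otimes p_{23}^*\cP^\natural$. By base change, the derived fiber of $\FM(N)$ at $y\in B$ is the de Rham cohomology of $N$ twisted by the connection $y$. For $y=0$ this gives 2. By Poincar\'e duality [V2] the derived fiber of $\FM(\mathbb DN)$ at $y$ is dual to that of $\FM(N)$ at $-y$. For general $y$ this gives 3. \qed

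\section{Frobenius and the level}\label{level}

Put $T=F_+$. We use the following results of Berthelot. The category $\bD_\dagger$ is the direct limit of the $\bD_m$. The functors $e$ given by extension of scalars to a higher level are exact, and they commute with proper direct images, exterior products and duality; see [B1, 3.5, 3.6] and [B3, sections 3, 4]. On $\bD_\dagger$ the functor $T$ is an exact autoequivalence, quasi-inverse to the Frobenius pullback [B2, 4.2.4].

\begin{Lemma}\label{lev}
Extension of scalars induces an equivalence $\bD_0[T^{-1}]\cong\bD_\dagger$.
\end{Lemma}

{\it Proof}. We have $\bD_\dagger=\bD_\dagger[T^{-1}]=\varinjlim_m\bD_m[T^{-1}]$. So it suffices to show that $\bD_0[T^{-1}]\to\bD_m[T^{-1}]$ is an equivalence for each $m$. Choose $n$ such that $(p^m)!$ divides $\varpi^n$.

We claim that the lattice $F^{n*}\cD^{(0)}$ in the transfer bimodule $F^{n*}\cD^{(0)}_\Q$ is stable under the left action of $\cD^{(m)}$. This ring is generated by operators $P$ of order at most $p^m$ [B1, 2.2.5]. For a local function $f$ write $P\circ f=\sum g_\alpha\partial^\alpha$. Then $g_0=P(f)$ and all $(p^m)!\,g_\alpha$ are integral. For a section $P'$ of $\cD^{(0)}$ we have
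$$P\cdot(f\otimes P')=\sum_\alpha g_\alpha\otimes dF^n(\partial)^\alpha P'\ .$$
Since $dF^n$ is divisible by $\varpi^n$, all terms are integral. This proves the claim.

After completion, $F^{n*}\hat\cD^{(0)}_\Q$ is therefore a $(\hat\cD^{(m)}_\Q,\hat\cD^{(0)}_\Q)$-bimodule, locally free of finite rank on the right. The derived tensor product with it defines a functor $h:\bD_m\to\bD_0$. Associativity of the tensor product gives $h\circ e\cong T^n$ on $\bD_0$ and $e\circ h\cong T^n$ on $\bD_m$, compatibly with the isomorphism $eT^n\cong T^ne$. So both $\bD_0[T^{-1}]$ and $\bD_m[T^{-1}]$ are the direct limit of the system $\bD_0\to\bD_m\to\bD_0\to\cdots$ defined by $e$ and $h$. \qed

\medskip
Together with proposition \ref{FM} we obtain an equivalence of triangulated categories
$$\Phi:\ \bD_\dagger\ \cong\ D^b_{coh}(B)[(\phi^*)^{-1}]$$
that transforms $T$ into $\phi^*$. The category of periodic objects of $\bD_\dagger$ thus carries two kinds of truncation functors. The periodic objects concentrated in degree zero form the category $\cM$ of periodic coherent $\cD^\dagger_\Q$-modules for the first kind, and the category $\cE$ for the second kind.

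Since $\phi$ is etale and fixes the origin, it induces an automorphism of the field $\Omega$. So tensoring the stalk of $\cH^i$ at the origin with $\Omega$ passes to the direct limit. Composing with $\Phi$ we get a cohomological functor $(\omega^i)_{i\in\Z}$ on $\bD_\dagger$, and $\dim_\Omega\omega^i(x)$ is the rank of $\cH^i\Phi(x)$.

\section{A vanishing theorem}\label{vanish}

The modules in $\cM$ are not assumed to be holonomic. Nevertheless they satisfy generic vanishing.

\begin{Proposition}\label{GV}
For $M\in\cM$ we have $\omega^i(M)=0$ for all $i\neq0$.
\end{Proposition}

{\it Proof}. Let $n$ be a period of $M$. By lemma \ref{lev} and the exactness of $e$, we have $M\cong e(N)$ for a coherent $\hat\cD^{(0)}_\Q$-module $N$, and $T^{c+n}N\cong T^cN$ for some $c$. Choose a coherent lattice $N^\circ\subset N$ and let $\overline N$ be its reduction modulo $\varpi$.

{\it First step}. On $X_0$ the invariant vector fields generate a polynomial ring $\mathfrak u=\kappa[\partial_1,\dots,\partial_g]$ in $\overline\cD$. The elements $\partial_i^p-\partial_i^{[p]}$ generate a subring $\mathfrak z\subset\mathfrak u$ that is central in $\overline\cD$, and $\mathfrak u$ is free of rank $p^g$ over $\mathfrak z$. Let $Q$ be the fraction field of $\mathfrak z$. A coherent $\overline\cD$-module $N'$ defines a coherent sheaf $N'_Q=N'\otimes_{\mathfrak z}Q$ on $X_0\otimes_\kappa Q$. Fix an ample line bundle $L$ on $X_0$ and let $P_{N'}(t)$ be the Hilbert polynomial of $N'_Q$. It is additive, so it is defined for complexes.

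For an induced module $N'=\cF\otimes\overline\cD$, the order filtration shows that $N'_Q$ is a successive extension of $p^g$ copies of $\cF\otimes_\kappa Q$. So $P_{N'}(t)=p^g\chi(\cF\otimes L^t)$. Since $F_+(\cF\otimes\overline\cD)=F_*\cF\otimes\overline\cD$ and $F^*L\cong L^q$, induced modules satisfy
\begin{equation}\label{hilb}
P_{F_+N'}(t)=P_{N'}(qt)\ .
\end{equation}
They generate the Grothendieck group of $D^b_{coh}(\overline\cD)$. Indeed, by proposition \ref{FM} this says that $r^*:K^0(\hat X_0)\to K^0(X_0^\natural)$ is surjective, which holds for an affine space bundle. So (\ref{hilb}) is true in general.

The derived reduction of a coherent $\varpi$-power torsion module has class zero. So reduction is well defined on the Grothendieck group of $\bD_0$, and it commutes with $F_+$. Now $T^{c+n}N\cong T^cN$ gives $P_{\overline N}(q^{c+n}t)=P_{\overline N}(q^ct)$. Hence $P_{\overline N}$ is constant, and $\overline N_Q$ has finite support.

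{\it Second step}. By lemma \ref{kernel}, the complex $r_*\FM(\overline N)\otimes_{\mathfrak z}Q$ is the Mukai transform of $\overline N_Q$. By the first step it is concentrated in degree zero. Since $r$ is affine, the sheaves $\cH^i\FM(\overline N)$ for $i\neq0$ are $\mathfrak z$-torsion.

An element $z\neq0$ of $\mathfrak z$ acts on $\cP^\natural$ by a function on $X_0\times X_0^\natural$, hence by a function on $X_0^\natural$. It acts on $\FM(\overline N)$ by the same function. This function is not zero: on the space $V\otimes\kappa$ of connections on the trivial bundle it is the polynomial $z\in\mathfrak u$ itself. So $\FM(\overline N)$ is a vector bundle in degree zero on a dense open subset of $X_0^\natural$. By Nakayama's lemma the same holds for the perfect complex $\FM(N^\circ)$ on the corresponding formal open subset. Since $B$ is smooth and connected, $\cH^i\FM(N)$ has rank zero for $i\neq0$. \qed

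\medskip
Thus $\omega^0$ is exact on $\cM$. Let $\overline\cM$ be the quotient of $\cM$ by its kernel.

\begin{Corollary}\label{equiv}
The functor $\Psi=\cH^0\circ\Phi$ induces an equivalence $\overline\cM\cong\overline\cE$. For every periodic object $x$ of $\bD_\dagger$ we have $\cH^i\Phi(x)\cong\Psi(\cH^ix)$ in $\overline\cE$.
\end{Corollary}

{\it Proof}. Consider the natural maps of periodic objects $x\leftarrow\tau_{\leq0}x\to\cH^0x$. For both kinds of truncation they induce isomorphisms on $\omega^0$. For sheaves this is clear, and for modules it follows from proposition \ref{GV}. The categories $\overline\cM$ and $\overline\cE$ are obtained by inverting the morphisms on which $\omega^0$ is bijective. Hence $\cH^0\Phi$ and $\cH^0\Phi^{-1}$ descend to the quotients. Applying $\cH^0$ of one kind to the above maps for the other kind shows that these two functors are quasi-inverse to each other. It also gives the last assertion. \qed

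\medskip
Let $\cM_{hol}\subseteq\cM$ be the Serre subcategory of holonomic modules. By Virrion [V1, chapters II and III], biduality holds for periodic objects of $\bD_\dagger$, and $\mathbb D$ preserves $\cM_{hol}$. Moreover, for any $M\in\cM$ the complex $\mathbb DM$ lies in degrees $\leq0$ and $\cH^0\mathbb DM$ is holonomic.

\begin{Lemma}\label{hol}
Every $M\in\cM$ is isomorphic in $\overline\cM$ to a holonomic object.
\end{Lemma}

{\it Proof}. By propositions \ref{FM}.3 and \ref{GV} we have $\omega^i(\mathbb DM)=0$ for $i\neq0$. So by corollary \ref{equiv} all $\omega^i$ vanish on $\tau_{<0}\mathbb DM$, and then also on its dual. This dual is the cone of the morphism $\mathbb D(\cH^0\mathbb DM)\to M$, whose source is holonomic. \qed

\section{Grothendieck rings}\label{Groth}

Fix isomorphisms $\Lambda\cong\overline E\cong\mathbb C$. We use the following two results.

\medskip
{\it The $p$-adic formalism}. On a smooth projective formal scheme, a coherent $\cD^\dagger_\Q$-module with Frobenius structure is holonomic if and only if it is overholonomic [C], [CT]. So the holonomic modules with a structure of period $n$ are the $p$-adic analog of perverse Weil sheaves on $X_n=X_0\otimes\mathbb F_{q^n}$, in the sense of [AC] and [A]. By these papers they have the six operations, the trace formula, the Cebotarev theorem, and a theory of weights in which intermediate extensions preserve purity. The simple objects are the intermediate extensions of irreducible overconvergent $F$-isocrystals on smooth locally closed subvarieties. The underlying modules have finite length, and their Hom spaces have finite dimension.

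\medskip
{\it Companions}. On a smooth variety over a finite field there is a bijection between irreducible smooth Weil $\Lambda$-sheaves and irreducible overconvergent $F$-isocrystals over $\overline E$ that preserves the characteristic polynomials of Frobenius at all closed points. All these objects are pure. For curves this is due to Lafforgue and Abe [A]. In general, the passage from $p$ to $l$ is proved in [AE] and [K1], following Deligne and Drinfeld, and the passage from $l$ to $p$ in [K2].

\medskip
By stratification and the Cebotarev theorem, it follows that the Grothendieck groups of the two theories on $X_n$ embed into the functions on $\coprod_jX_0(\mathbb F_{q^{nj}})$ and have the same image. Let $\gamma$ be the resulting isomorphism from the $l$-adic to the $p$-adic Grothendieck group. It commutes with twists, with extension of the finite field and with restriction to subvarieties. By the trace formula it also commutes with convolution, with $[b]_*$ and with the Euler characteristic. The next lemma is Gabber's theorem on independence of $l$ in this setting; we recall the argument.

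\begin{Lemma}\label{gabber}
The map $\gamma$ induces a bijection between the classes of simple objects.
\end{Lemma}

{\it Proof}. First, $\gamma$ commutes with duality. Indeed, the trace functions of an object determine the Frobenius eigenvalues on the virtual cohomology of its tensor products with the character sheaves of the Lang coverings. By Poincar\'e duality they therefore determine all Fourier coefficients of the trace functions of the dual object, by the same formula in both theories.

Let $K$ and $M$ be the intermediate extensions of two irreducible companions on a smooth subvariety. They are pure of the same weight $w$. Let $i$ be the inclusion of the boundary of this subvariety. Then $\Delta=\gamma[K]-[M]$ equals $\gamma[i^*K]-[i^+M]$. Both restrictions lie in negative perverse degrees and have weights $\leq w$, so their simple constituents have weights $<w$. By induction on the dimension of the support, $\Delta$ is a combination of simple objects of weights $<w$. For the same reason $\mathbb D\Delta$ is a combination of simple objects of weights $<-w$. Hence $\Delta=0$. \qed

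\begin{Lemma}\label{twist}
A simple object of $\cM_{hol}$ has a simple underlying module, and this module determines the object up to a twist. Hence the class of a periodic holonomic complex in $K^0(\cM_{hol})$ modulo twists does not depend on its periodic structure.
\end{Lemma}

{\it Proof}. Let $M$ be a simple object of period $n$, and let $N$ be a simple submodule of the underlying module. The functor $T^n$ permutes the finitely many isomorphism classes of such submodules, so $N$ admits a periodic structure. A common iterate of the two structures acts on the finite dimensional $\overline E$-vector space $Hom(N,M)$. An eigenvector embeds a twist of $N$ into $M$, so $N=M$. Uniqueness up to a twist follows from Schur's lemma. \qed

\medskip
In the same way, the simple objects of $P(X)$ correspond to the simple perverse Weil sheaves on $X_n$, in the limit over $n$ and up to twists; compare [BBD, 5.3.9].

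\begin{Theorem}\label{compare}
For liftable $X$ there is an isomorphism between the representation rings of $\bG$ and $\bH$ that induces a bijection of irreducible representations and transforms $[b]_*$ into $[b]^*$.
\end{Theorem}

{\it Proof}. By lemmas \ref{gabber} and \ref{twist}, $\gamma$ matches the simple objects of $P(X)$ with the simple objects of $\cM_{hol}$ up to twists. By propositions \ref{FM}.2 and \ref{GV} the Euler characteristic corresponds to $\dim\omega^0$. So the negligible simple objects correspond to those that vanish in $\overline\cM$. By lemma \ref{hol} the remaining simple objects of $\cM_{hol}$ represent all simple objects of $\overline\cM$, each exactly once. By corollary \ref{equiv} and lemma \ref{H}, the map $\Psi\circ\gamma$ is therefore a bijection between the irreducible representations of $\bG$ and of $\bH$. Extend it additively.

Let $M,N\in\cM_{hol}$. The periodic complex $\Phi(M)\otimes^L\Phi(N)$ has the class $[\Psi M]\cdot[\Psi N]$ in $K^0(\overline\cE)$. By proposition \ref{FM}.1 it corresponds under $\Phi$ to the complex $M*N$ with some periodic structure. By corollary \ref{equiv} its class is therefore $\Psi$ of the class of $M*N$ with this structure. By lemma \ref{twist}, modulo twists we may replace this structure by the usual Frobenius structure of $M*N$. Since $\gamma$ commutes with convolution, $\Psi\circ\gamma$ is multiplicative. The same argument applies to $[b]_+M$ and $[b]^*\Phi(M)$. \qed

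\medskip
{\it Proof of proposition \ref{key}}. The quotients of a pro-reductive group correspond to the nonempty sets of irreducible representations that are closed under duals and under constituents of tensor products. A quotient is algebraic if and only if its set is finitely generated. It is connected if and only if its set has no finite closed subset other than $\{\mathbf 1\}$ [DM, 2.20--2.22]. So theorem \ref{compare} gives an order preserving bijection between the connected algebraic quotients of $\bG$ and of $\bH$. Corresponding quotients are isomorphic, because connected reductive groups with isomorphic Grothendieck semirings are isomorphic [KLV, th.~1.2].

Let $\sigma:\bH\to G'$ correspond to $\rho:\bG\to G$. By lemma \ref{H} the group $G'$ is semisimple, and we can view $\sigma$ as a homomorphism on $\Pi$. By corollary \ref{cover} some $\sigma_b$ has a lift $\tilde\sigma:\Pi\to\tilde G'$ to the universal covering of $G'$.

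The map $\rho_b$ is surjective, since $G$ is connected. So $[b]_*$ sends the irreducible representations of $G$ to pairwise non-isomorphic simple objects. By theorem \ref{compare}, $[b]^*$ does the same for $G'$. Hence $\sigma_b$ is surjective [DM, 2.21], and so is $\tilde\sigma$. As a surjection onto a semisimple group, $\tilde\sigma$ factors over $\Pi^{red}$ and is trivial on the central pro-torus $\Theta^\vee$. So it defines a simply connected quotient of $\bH$ that dominates the quotient $\sigma_b$. The latter corresponds to $\rho_b$. The quotient of $\bG$ corresponding to $\tilde\sigma$ is therefore simply connected and semisimple, and it dominates $\rho_b$. This completes the proof of proposition \ref{key}, and hence of theorems \ref{main} and \ref{lifting}. \qed

\medskip
{\bf Remark}. The preprint [K2] is used only to know that every simple object of $P(X)$ has a $p$-adic companion. Without it, the same proof gives the two theorems for the quotient of $\bG$ defined by the objects that have one. These include the intersection complexes of all subvarieties of $X$.

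\bigskip\noindent
{\bf References}

{\small\parindent0pt\parskip4pt

[A] Abe T., {\it Langlands correspondence for isocrystals and the existence of crystalline companions for curves}, J. Amer. Math. Soc. 31 (2018), 921--1057

[AC] Abe T., Caro D., {\it Theory of weights in $p$-adic cohomology}, Amer. J. Math. 140 (2018)

[AE] Abe T., Esnault H., {\it A Lefschetz theorem for overconvergent isocrystals with Frobenius structure}, Ann. Sci. \'Ec. Norm. Sup. 52 (2019)

[BBD] Beilinson A., Bernstein J., Deligne P., {\it Faisceaux pervers}, Ast\'erisque 100 (1982)

[B1] Berthelot P., {\it $\cD$-modules arithm\'etiques I}, Ann. Sci. \'Ec. Norm. Sup. 29 (1996)

[B2] Berthelot P., {\it $\cD$-modules arithm\'etiques II}, M\'em. Soc. Math. France 81 (2000)

[B3] Berthelot P., {\it Introduction \`a la th\'eorie arithm\'etique des $\cD$-modules}, Ast\'erisque 279 (2002)

[C] Caro D., {\it Stabilit\'e de l'holonomie sur les vari\'et\'es quasi-projectives}, Compos. Math. 147 (2011)

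[CT] Caro D., Tsuzuki N., {\it Overholonomicity of overconvergent $F$-isocrystals over smooth varieties}, Ann. of Math. 176 (2012)

[Ch] Chin C., {\it Independence of $\ell$ of monodromy groups}, J. Amer. Math. Soc. 17 (2004)

[Co] Coulembier K., {\it Tannakian categories in positive characteristic}, Duke Math. J. 169 (2020)

[DA] D'Addezio M., {\it The monodromy groups of lisse sheaves and overconvergent $F$-isocrystals}, Selecta Math. 26 (2020)

[DM] Deligne P., Milne J., {\it Tannakian categories}, in: Lecture Notes in Math. 900, Springer (1982)

[Ha] Hansen D., {\it Vanishing and comparison theorems in rigid analytic geometry}, Compos. Math. 156 (2020)

[H] Huber R., {\it \'Etale cohomology of rigid analytic varieties and adic spaces}, Vieweg (1996)

[KLV] Kazhdan D., Larsen M., Varshavsky Y., {\it The Tannakian formalism and the Langlands conjectures}, Algebra Number Theory 8 (2014)

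[K1] Kedlaya K., {\it \'Etale and crystalline companions, I}, \'Epijournal G\'eom. Alg\'ebrique 6 (2022)

[K2] Kedlaya K., {\it \'Etale and crystalline companions, II}, arXiv:2008.13053

[Kr1] Kr\"amer T., {\it Characteristic cycles and the microlocal geometry of the Gauss map, I}, arXiv:1604.02389

[Kr2] Kr\"amer T., {\it Characteristic cycles and the microlocal geometry of the Gauss map, II}, arXiv:1807.01929

[KrW] Kr\"amer T., Weissauer R., {\it Vanishing theorems for constructible sheaves on abelian varieties}, J. Algebraic Geom. 24 (2015), 531--568

[L] Laumon G., {\it Transformation de Fourier g\'en\'eralis\'ee}, arXiv:alg-geom/9603004

[Lu] L\"utkebohmert W., {\it Der Satz von Remmert-Stein in der nichtarchimedischen Funktionentheorie}, Math. Z. 139 (1974)

[MM] Mazur B., Messing W., {\it Universal extensions and one dimensional crystalline cohomology}, Lecture Notes in Math. 370, Springer (1974)

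[M] Mukai S., {\it Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J. 81 (1981)

[P] Podelski C., {\it Tannaka groups of holonomic $\cD$-modules on semi-abelian varieties are almost connected}, arXiv:2611.22919

[PR] Polishchuk A., Rothstein M., {\it Fourier transform for $D$-algebras, I}, Duke Math. J. 109 (2001)

[R] Rothstein M., {\it Sheaves with connection on abelian varieties}, Duke Math. J. 84 (1996)

[T] Tate J., {\it Classes d'isog\'enie des vari\'et\'es ab\'eliennes sur un corps fini (d'apr\`es T. Honda)}, S\'em. Bourbaki 352 (1968)

[Vg] Viguier F., {\it Fourier-Mukai transform for $\hat\cD^{(0)}$-modules over formal abelian schemes}, arXiv:2207.01857

[V1] Virrion A., {\it Dualit\'e locale et holonomie pour les $\cD$-modules arithm\'etiques}, Bull. Soc. Math. France 128 (2000)

[V2] Virrion A., {\it Trace et dualit\'e relative pour les $\cD$-modules arithm\'etiques}, in: Geometric aspects of Dwork theory, de Gruyter (2004)

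[W] Weissauer R., {\it Why certain Tannaka groups attached to abelian varieties are almost connected}, arXiv:1207.4039

[W2] Weissauer R., {\it Vanishing theorems for abelian varieties over finite fields}, arXiv:1407.0844

}

\end{document}
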